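# The Error Term in the Weyl Formula for Almost Every Flat Torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for almost every two-dimensional flat torus $M$,
$$\#\{E_n\le R^2\}=\frac{\operatorname{Vol}M}{4\pi}R^2+O(R^{4/7+\varepsilon}),\qquad R\to\infty .$$
Equivalently, the circle problem for almost every ellipse holds with the exponent $4/7=0.571\ldots$, for all radii. This is well below $5/8$, the expected limit of the Bombieri–Iwaniec method. The conjectured exponent $1/2$ is not reached. The proof combines decoupling for the cone of degenerate quadratic forms with an eighth moment estimate, obtained by counting phase functions with an almost singular zero.

## 1. Introduction

For $z=x+iy$, $y>0$, let $\mathcal L_z=\mathbf Zz+\mathbf Z$, let $\mathcal L_z^*$ be the dual lattice, and let $M_z=\mathbf R^2/2\pi\mathcal L_z^*$. Every flat two-dimensional torus is similar to some $M_z$. The energy levels of a free particle on $M_z$ with Aharonov–Bohm flux $\alpha\in\mathbf R^2$ are
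$$E_{mn}=|(m+\alpha_1)z+n+\alpha_2|^2,\qquad (m,n)\in\mathbf Z^2 .$$
For $\alpha=0$ they are the eigenvalues of $-\Delta$. Write
$$N(R;z)=\#\{E_{mn}\le R^2\}=\frac{\operatorname{Vol}M_z}{4\pi}R^2+\Lambda(R;z).\tag{1.1}$$
Thus $\Lambda$ is the error term for the number of lattice points in an ellipse.

Bleher showed that $R^{-1/2}\Lambda(R)$ is a nonzero almost periodic function of the Besicovitch class $B^2$, first for convex ovals [Ble1] and then for surfaces of revolution with a twist [Ble2]. So $\Lambda(R)$ has size $R^{1/2}$ in mean square. Hardy's conjecture [Har], made for the circle and expected for every ellipse, says that essentially the same bound holds at every radius:
$$\Lambda(R)=O(R^{1/2+\varepsilon}).$$
The classical estimate of Sierpiński and van der Corput is $O(R^{2/3})$. Developing the method of Bombieri, Iwaniec and Mozzochi [IM], Huxley [Hux] proved
$$\Lambda(R)=O(R^{131/208+\varepsilon}),\qquad 131/208=0.6298\ldots$$
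For the circle, Li and Yang [LY] obtained $0.6289\ldots$; see also the recent preprint [CGZZ].

Averaging over the center of the ellipse [Ken], or over its shape [PT], [HIW], gives the conjectured size at a *fixed* radius. The exceptional ellipses then depend on the radius. We have not found in the literature a bound for almost all $z$ and all $R$ that improves on the bounds valid for all $z$. Our main result is the following.

**Theorem 1.1.** *Let $\alpha\in\mathbf R^2$ be fixed. For almost every $z$ and every $\varepsilon>0$,*
$$\Lambda(R;z)=O(R^{4/7+\varepsilon}),\qquad R\to\infty.$$

It follows from a maximal inequality.

**Theorem 1.2.** *Let $\mathcal K$ be a compact subset of the upper half-plane and $\varepsilon>0$. Then for all $X\ge1$ and all $\alpha$,*
$$\Big(\int_{\mathcal K}\sup_{X\le R\le 2X}|\Lambda(R;z)|^6\,dx\,dy\Big)^{1/6}\le C(\mathcal K,\varepsilon)\,X^{4/7+\varepsilon}.\tag{1.2}$$

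**Corollary.** *Let $4/7<\theta<2/3$. The set of $z$ for which $\Lambda(R;z)$ is not $O(R^\theta)$ has Hausdorff dimension at most*
$$2-\frac{6(\theta-4/7)}{2-\theta}.$$

Here is the idea of the proof. Poisson summation expresses $\Lambda$ through the functions $\exp(2\pi i\sqrt{P(v)})$, $v\in\mathbf Z^2$, of a quadratic form $P$. These are plane waves in $P$ with frequencies on a cone. The decoupling theorem of Bourgain and Demeter [BD] therefore controls the sixth moment, as in Wolff's approach to local smoothing [Wol]. This alone gives the exponent $3/5$, and decoupling without loss stops at the sixth moment.

To reach the eighth moment we use the nonlinearity of the square root. An 8-tuple of lattice vectors contributes only if its phase, as a function of $z$, has an almost singular zero. The phase satisfies an elliptic equation, so its sublevel sets shrink at a definite rate. It is then enough to count tuples at a much coarser precision, where a classical $2/3$-estimate applies.

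The paper is organized as follows. Section 2 reduces the problem to exponential sums. Section 3 is auxiliary and treats sublevel sets. In Section 4 we derive a maximal estimate from two moment lemmas, which are proved in Section 5. Section 6 proves the theorems and the corollary. The Appendix contains the $2/3$-estimate.

*Notation.* We put $e(t)=\exp(2\pi it)$. The point $z$ lies in a fixed compact rectangle of the upper half-plane, which we enlarge slightly when needed. We write $A\ll B$ for $A\le CB$, and $A\lesssim B$ for $A\le CX^{c\varepsilon}B$. Here $\varepsilon>0$ is arbitrarily small, $c$ is absolute, and $C$ may depend on $\varepsilon$ and on the rectangle. We may assume that $X$ is large.

## 2. Reduction to Exponential Sums

Let $\varphi\ge0$ be a smooth radial function of integral 1 supported in the unit disc, and let $\eta=X^{-3/7}$. Define $N_\eta(R)$ like $N(R)$, with the characteristic function of the disc replaced by its convolution with $\eta^{-2}\varphi(\cdot/\eta)$. Put $\Lambda_\eta(R)=N_\eta(R)-\pi R^2/y$. Since $N_\eta(R-\eta)\le N(R)\le N_\eta(R+\eta)$,
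$$\sup_{X\le R\le2X}|\Lambda(R)|\ll X^{4/7}+\sup_{X/2\le R\le3X}|\Lambda_\eta(R)|.$$

The dual lattice consists of the points $\xi_v=i(mz+n)/y$, $v=(m,n)\in\mathbf Z^2$. By Poisson summation and the asymptotics of the Bessel function $J_1$,
$$\Lambda_\eta(R)=\frac{R^{1/2}}{\pi y}\sum_{v\ne0}\frac{\hat\varphi(\eta\xi_v)\,e(n\alpha_1-m\alpha_2)}{|\xi_v|^{3/2}}\cos\Big(2\pi R|\xi_v|-\frac{3\pi}4\Big)+O(R^{-1/2}).$$
Put $R=Xy\rho$. Then $\rho$ lies in a fixed compact interval $\mathcal I\subset(0,\infty)$.

We call
$$S(\rho,z)=\sum_{L\le|v|<2L}a_v(z)\,e(X\rho|mz+n|)\tag{2.1}$$
an *admissible sum of length $L$* if the $a_v$ are smooth, with derivatives of each order bounded uniformly in $v,L,X$. Put
$$T=XL,\qquad S^*(z)=\sup_{\rho\in\mathcal I}|S(\rho,z)|.$$
The terms with $|v|>X^{3/7+\varepsilon}$ are negligible because $\hat\varphi$ decays rapidly. Splitting the others dyadically, we get
$$\sup_{X\le R\le2X}|\Lambda(R;z)|\ll X^{4/7}+X^{1/2}\sum_S L^{-3/2}S^*(z).\tag{2.2}$$
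The last sum is over $O(\log X)$ admissible sums of lengths $L\le X^{3/7+\varepsilon}$.

If $S$ is admissible, so is $T^{-1}\partial_\rho S$. We will use this together with the elementary inequality
$$\sup_{\mathcal I}|G|^2\ll T\int_{\mathcal I}\big(|G|^2+|T^{-1}\partial_\rho G|^2\big)\,d\rho .\tag{2.3}$$

## 3. Sublevel Sets of the Phase Function

For $v=(m,n)$ write $mz+n=Lr e^{i\theta}$, where $r=r(v)>0$ and $\theta=\theta(v)$ also depend on $z$. In this section we study the functions
$$f(z)=\sum_{i=1}^8\pm\, r(v_i),\qquad L\le|v_i|<2L .\tag{3.1}$$
Let $D_j(z)=|\nabla^jf(z)|$, so that $D_0=|f|$ and $D_j\ll1$. The identities $\Delta|mz+n|=m^2/|mz+n|$ and $\partial_y|mz+n|=m^2y/|mz+n|$ give
$$y\,\Delta f=\partial_yf .\tag{3.2}$$

The functions $f$ belong to one semialgebraic family. We will use the fact that the sets of a semialgebraic family have a uniformly bounded number of connected components [BCR, Section 9.3].

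**Lemma 3.1.** *(a) If $\phi$ is a trigonometric polynomial in $2\theta$ of degree $l\le4$ with bounded coefficients, then*
$$\Big|\sum_i\pm\, r(v_i)\phi(\theta(v_i))\Big|\ll\max_{0\le j\le l}D_j(z).$$
*(b) For any two points $z,z'$ we have $D_5(z')\ll\max_{1\le j\le4}D_j(z)$.*

*Proof.* Let $r_i=r(v_i)$ and $\omega_i=e^{-2i\theta(v_i)}$. Since $m/(mz+n)=(1-e^{-2i\theta})/(2iy)$,
$$\partial_z^a\partial_{\bar z}^bf=c_{ab}\,y^{-a-b}\sum_i\pm\, r_i(1-\omega_i)^a(1-\omega_i^{-1})^b,\qquad c_{ab}\ne0 .\tag{3.3}$$
Taking $b=0$ and $a\le l$, and conjugating, we obtain (a).

Put $u_l=\sum\pm r_i(1-\omega_i)\omega_i^l$ and $A(z)=(D_1^2+\dots+D_4^2)^{1/2}$. By (3.3), $u_0,\dots,u_3$ are $O(A)$. As $u_{-l-1}=-\overline{u_l}$, the eight consecutive terms $u_{-4},\dots,u_3$ are $O(A)$.

The sequence $u_l$ satisfies the recurrence with characteristic polynomial $\prod_{i=1}^8(t-\omega_i)$. Its coefficients are bounded and the two extreme ones have modulus 1. Hence $u_l=O(A)$ for each fixed $l$. By (3.3), every derivative of $f$ of positive order is a bounded combination of the $u_l$, so $D_5\ll A$. It follows that $|\nabla A^2|\ll A^2$, and therefore $A(z')\ll A(z)$. This proves (b).

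**Lemma 3.2.** *There is $d_0>0$ such that, if $\Gamma$ is a connected set of diameter $d\in(0,d_0]$ and $z\in\Gamma$, then*
$$\sup_\Gamma D_1\gg\max_{1\le j\le4}D_j(z)\,d^{\,j-1}.$$

*Proof.* Let $B$ denote the right side. If the lemma fails, there is a sequence of data with $d\to0$, $B>0$ and $B^{-1}\sup_\Gamma D_1\to0$. Put
$$g(w)=B^{-1}(\partial_zf)(z+dw),\qquad |w|\le1 .$$
The 3-jet of $g$ at $0$ has norm comparable to 1. By Lemma 3.1(b) the fourth derivatives of $g$ are $O(d)$. So a subsequence converges in $C^3$ to a nonzero polynomial in $w,\bar w$. By (3.2), $|\partial_{\bar w}g|\ll d|g|$, and the limit is holomorphic.

The rescaled set $\Gamma$ meets each circle $|w|=s$ with $0<s<1/2$. Hence the limit has a zero on each of these circles, which is impossible. Lemma 3.2 is proved.

**Lemma 3.3.** *There is $c>0$ with the following property. Let $0<r\le1$ and $B>0$. Suppose that $D_j(z_0)r^j\le B$ for $1\le j\le4$, with equality for some $j=k\ge2$. Then on the disc $\mathcal D=\{|z-z_0|\le cr\}$ we have $D_j\ll Br^{-j}$ for $1\le j\le5$, and for $0<\lambda\le1$,*
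$$\operatorname{Area}\{z\in\mathcal D:|f(z)|\le\lambda B\}\ll\lambda^{2/k}\log(2/\lambda)\,r^2.\tag{3.4}$$

*Proof.* Lemma 3.1(b) gives $D_5\ll Br^{-5}$. Taylor's formula then gives the upper bounds. If $c$ is small, it also gives $D_k\ge Br^{-k}/2$ on $\mathcal D$.

Take $2c\le d_0$ and let $W_s=\{z\in\mathcal D:D_1\le sB/r\}$. This set has $O(1)$ components. By Lemma 3.2 each has diameter $O(rs^{1/(k-1)})$. For $s_0=\lambda^{1-1/k}$ we get $\operatorname{Area}W_{s_0}\ll\lambda^{2/k}r^2$.

The rest of $\mathcal D$ is covered by $O(\log(2/\lambda))$ sets $W_{2s}\setminus W_s$ with $s\ge s_0$. Consider the part of such a set where $|f|\le\lambda B$ and $|f_x|\ge|f_y|$. A horizontal line meets it in $O(1)$ intervals, each of length $O(\lambda r/s)$. Its projection to the $y$-axis has measure $O(rs^{1/(k-1)})$. So its area is
$$\ll r^2\lambda s^{-(k-2)/(k-1)}\le r^2\lambda^{2/k}.$$
The part where $|f_y|>|f_x|$ is treated in the same way. Lemma 3.3 is proved.

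## 4. Maximal Estimate

**Theorem 4.1.** *If $S$ is an admissible sum of length $L\le X^{1/2}$, then*
$$\|S^*\|_{L^6(\mathcal K)}\lesssim L^{3/2}\big(X^{1/14}+L^{1/6}\big).$$

*Proof.* For $L\le X^{1/7}$ the trivial bound $S^*\ll L^2$ is enough. For $L\ge X^{2/7}$ we use the sixth moment.

**Lemma 4.2.** *For $L\le X^{1/2}$,*
$$\int_{\mathcal I\times\mathcal K}|S|^6\lesssim L^6+L^{10}T^{-1}.$$

This lemma and the next are proved in Section 5. By (2.3) with $G=S^3$,
$$\|S^*\|_6\lesssim (TL^6+L^{10})^{1/6}\ll L^{3/2}\big(X^{1/6}L^{-1/3}+L^{1/6}\big).$$
For $L\ge X^{2/7}$ we have $X^{1/6}L^{-1/3}\le X^{1/14}$, as required.

It remains to consider
$$X^{1/7}\le L\le X^{2/7},\qquad\text{that is,}\qquad L^{9/2}\le T\le L^8 .\tag{4.1}$$
Here we use the decomposition of Bourgain and Guth [BG]. Fix an integer $K\ge7$ with $K^\varepsilon\ge6$, and then a sufficiently small $\delta_0>0$. Divide the circle of directions of $v$ into arcs of length $\delta_0$. Divide each arc into $K$ equal subarcs, and continue in this way. Let $S_I$ be the part of (2.1) in which the direction of $v$ belongs to the arc $I$. A *separated quadruple in $I$* consists of four pairwise nonadjacent arcs $I_1,\dots,I_4$ among the $K$ subarcs of $I$.

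**Lemma 4.3.** *Assume (4.1). Let $I$ have length $\delta$, where $L^{-1/4}\le\delta\le\delta_0$, and let $I_1,\dots,I_4$ be a separated quadruple in $I$. If $S_i$ is an admissible sum of length $L$ with directions in $I_i$, then*
$$\int_{\mathcal I\times\mathcal K}|S_1S_2S_3S_4|^2\lesssim\delta L^{47/4}T^{-1/2}+\delta^{-2}L^8 .$$

*End of the proof of Theorem 4.1.* Fix $(\rho,z)$. Among the seven subarcs $I'$ of $I$ with the largest $|S_{I'}|$ there is a separated quadruple. Therefore
$$|S_I|\le6\max_{I'}|S_{I'}|+K\max_{I_1,\dots,I_4}|S_{I_1}S_{I_2}S_{I_3}S_{I_4}|^{1/4}.\tag{4.2}$$

Put $\beta=L^{-1/2}X^{1/14}$. By (4.1), $L^{-1/4}\le\beta\le1$. Apply (4.2) repeatedly until the arcs are shorter than $\beta$, and then use $|S_I|\ll\beta L^2$. The accumulated power of 6 is $O(L^\varepsilon)$. We obtain
$$|S|^8\lesssim\beta^8L^{16}+\sum_{|I|\ge\beta}\ \sum_{I_1,\dots,I_4}|S_{I_1}S_{I_2}S_{I_3}S_{I_4}|^2 .$$

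There are $O(\log L)$ lengths $\delta$, and $O(\delta^{-1})$ quadruples for each. We apply (2.3) to each product, and then Lemma 4.3:
$$\int_{\mathcal K}(S^*)^8\lesssim\beta^8L^{16}+L^{47/4}T^{1/2}+\beta^{-3}L^8T .$$
The first term equals $L^{12}X^{4/7}$. The second equals $L^{49/4}X^{1/2}$. The third is at most $\beta^{-4}L^8T=L^{11}X^{5/7}$. By (4.1), neither of the last two exceeds the first. Hence $\|S^*\|_6\ll\|S^*\|_8\lesssim L^{3/2}X^{1/14}$. Theorem 4.1 is proved.

## 5. Proof of Lemmas

We need the following form of [BD, Theorem 1.2].

**Theorem BD.** *Let $\mathcal C$ be a compact piece of a nondegenerate quadratic cone in $\mathbf R^3$ that avoids the vertex. Divide $\mathcal C$ into sectors $\sigma$ of aperture $\gamma$. If $\hat F_\sigma$ is supported in the $\gamma^2$-neighborhood of $\sigma$, then*
$$\Big\|\sum_\sigma F_\sigma\Big\|_6\le C_\varepsilon\gamma^{-\varepsilon}\Big(\sum_\sigma\|F_\sigma\|_6^2\Big)^{1/2}.$$

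*Proof of Lemma 4.2.* As coordinates in place of $(\rho,z)$ we take the three coefficients of the form $P(v)=\rho^2|mz+n|^2$. Let $\chi(P)$ be a smooth cutoff equal to 1 on $\mathcal I\times\mathcal K$. On its support,
$$e\big(X\sqrt{P(v)}\big)=g(P(v)/L^2),\qquad g(s)=g_0(s)e(T\sqrt s),$$
with a fixed $g_0\in C_0^\infty(0,\infty)$.

The function $\hat g(t)$ is negligible unless $t\asymp T$, and $P(v)$ is linear in $P$. So, up to an error $O(T^{-100})$ in $L^6$, the $v$-th term of $\chi S$ has its spectrum within distance $T^\varepsilon$ of the segment
$$\{tL^{-2}(m^2,2mn,n^2):t\asymp T\}.$$
These segments lie on a cone. Divide the frequencies by $T$ and apply Theorem BD with $\gamma=\max(L^{-2},T^{\varepsilon-1/2})$:
$$\|\chi S\|_6^2\lesssim1+\sum_\sigma\|\chi S_\sigma\|_6^2 .$$

Let $\nu_\sigma$ be the number of terms in $S_\sigma$. Take two of them with $v'\ne\pm v$, and put $d=\min|v\pm v'|\ge1$. The gradient of $\sqrt{P(v)}-\sqrt{P(v')}$ in $P$ has length $\gg d$, and its derivatives of every order are $O(d)$. So the scalar product of the two terms is $O(X^{-100})$. Hence $\|\chi S_\sigma\|_2^2\ll\nu_\sigma$ and $\|\chi S_\sigma\|_6^6\ll\nu_\sigma^5$.

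Two vectors in the same sector satisfy $|mn'-nm'|\ll L^2\gamma$. By the divisor bound, each value of this determinant is taken $\lesssim L^2$ times. Thus $\sum\nu_\sigma^2\lesssim L^4\gamma$, while $\sum\nu_\sigma\ll L^2$. By Hölder's inequality,
$$\|\chi S\|_6^6\lesssim1+\Big(\sum\nu_\sigma^{5/3}\Big)^3\le1+\Big(\sum\nu_\sigma\Big)\Big(\sum\nu_\sigma^2\Big)^2\lesssim L^{10}\gamma^2 .$$
Lemma 4.2 is proved.

*Proof of Lemma 4.3.* Expanding the product gives a sum over tuples $(v_i,v_i')_{i\le4}$, where $v_i$ and $v_i'$ have lengths in $[L,2L)$ and directions in $I_i$. The phase of a tuple is $T\rho f(z)$, where
$$f=\sum_{i=1}^4\big(r(v_i)-r(v_i')\big)$$
is of the form (3.1). The arithmetic input is the following lemma, proved at the end of this section.

**Lemma 5.1.** *Fix $z$.*

*(a) Let $L^{-1}\le h\le1$. The number of tuples with $D_0\ll L^{-2}$, $D_1\ll L^{-1}$ and $D_2\ll h$ at $z$ is $\lesssim\delta L^{12}h^{5/4}$.*

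*(b) The number of tuples with $D_0,\dots,D_4\le L^{-2}$ at $z$ is $\ll\delta^{-2}L^8$.*

Put $\kappa=T^{\varepsilon-1/2}$. By (4.1), $\kappa\le L^{-2}$. Majorize the domain of integration by a smooth cutoff, and let $E_f$ be the set of $z$ in its support with
$$D_0\le\kappa^2,\qquad D_1\le\kappa .$$
Split the integral of each term by a smooth function of $D_1^2/\kappa^2$. Where $D_1\ge\kappa/2$, each integration by parts in $z$ gains a factor $(T\kappa^2)^{-1}=T^{-2\varepsilon}$. In the other part, at those $z$ where $D_0>\kappa^2$, each integration by parts in $\rho$ gains the same factor. Therefore
$$\int|S_1S_2S_3S_4|^2\ll1+\sum_{\text{tuples}}\operatorname{Area}E_f .\tag{5.1}$$

For $z\in E_f$ put
$$r_z=\min_{2\le j\le4}\big(L^2D_j(z)\big)^{-1/j}.$$
If $r_z\ge1$, then $D_0,\dots,D_4\le L^{-2}$ at $z$. By Fubini's theorem and Lemma 5.1(b), such points contribute $O(\delta^{-2}L^8)$ to (5.1).

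Let $E_f^k$ be the set of the other points of $E_f$ at which the minimum is attained for $j=k$. At such a point $r_z\gg L^{-2/k}$, and Lemma 3.3 applies with $B=L^{-2}$ and $r=r_z$. The disc $\mathcal D$ of that lemma lies in a set
$$U_f^k=\{D_0\ll L^{-2},\ D_1\ll L^{-1},\ D_2\ll L^{-2+4/k}\}.$$
By (3.4) with $\lambda=L^2\kappa^2$, the proportion of $\mathcal D$ occupied by $E_f$ is $\lesssim(L^2/T)^{2/k}$.

By the Vitali lemma, $E_f^k$ is covered by a family of these discs whose concentric fifths are disjoint. Hence
$$\operatorname{Area}E_f^k\lesssim(L^2/T)^{2/k}\operatorname{Area}U_f^k .$$
Now sum over tuples and use Lemma 5.1(a) with $h=L^{-2+4/k}$:
$$\sum_{\text{tuples}}\operatorname{Area}E_f^k\lesssim\delta L^{19/2}\big(L^{9/2}/T\big)^{2/k}.$$
Since $T\ge L^{9/2}$, the right side is largest for $k=4$, when it equals $\delta L^{47/4}T^{-1/2}$. Lemma 4.3 is proved.

*Proof of Lemma 5.1.* The map from the direction of $v$ to $\theta(v)$ is bi-Lipschitz, uniformly in $z$. Let $\theta_0$ be the image of the center of $I$, and put $\psi=\theta-\theta_0$. Define
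$$\phi_{2l}(\psi)=\sin^{2l}\psi,\qquad\phi_{2l-1}(\psi)=\sin^{2l-1}\psi\cos\psi,\qquad\Phi_j(v)=r(v)\,\phi_j(\psi(v)).$$
Both $\phi_{2l}$ and $\phi_{2l-1}$ are trigonometric polynomials of degree $l$ in $2\theta$. So Lemma 3.1(a) gives
$$\Big|\sum_{i=1}^4\big(\Phi_j(v_i)-\Phi_j(v_i')\big)\Big|\ll\max_{l\le\lceil j/2\rceil}D_l,\qquad0\le j\le7 .\tag{5.2}$$
Let $\Sigma_i$ be the set of $v\in\mathbf R^2$ with $L/2\le|v|\le3L$ and direction within $\delta/(4K)$ of $I_i$.

*Step 1: a volume estimate.* Let $q=2$ or $4$. Let $\ell_0\ge L^{-1}$, and $\ell_j\ge(L\delta)^{-1}$ for $1\le j<2q$. Consider the integer points of $\Sigma_1\times\dots\times\Sigma_q$ for which each of the quantities
$$\mu_j=\delta^{-j}\sum_{i\le q}\Phi_j(v_i),\qquad0\le j<2q,$$
lies in a given interval of length $O(\ell_j)$. We claim that their number is
$$\ll(L^2\delta)^q\prod_{j<2q}\min(1,\ell_j).\tag{5.3}$$

Use the coordinates $r_i=r(v_i)$ and $s_i=\psi(v_i)/\delta$. They are bounded, $r_i\asymp1$, and $|s_i-s_l|\gg1$ for $i\ne l$. The area element is comparable to $L^2\delta\,dr_i\,ds_i$. We have $\delta^{-j}\phi_j(\delta s)=s^j+O(\delta^2)$ in $C^1$. By the confluent Vandermonde formula, the Jacobian of the map $(r_i,s_i)\mapsto(\mu_j)$ is
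$$\pm\prod_ir_i\prod_{i<l}(s_i-s_l)^4+O(\delta^2).$$
It is bounded away from zero if $\delta_0$ is small. The fibers of the map are then discrete, and they have $O(1)$ points because the map is semialgebraic in the $v_i$.

Moving each $v_i$ within a unit square changes $\mu_0$ by $O(L^{-1})$ and the other $\mu_j$ by $O((L\delta)^{-1})$. Also $\mu_j=O(1)$. Comparing the number of integer points with the volume of the unit cubes around them gives (5.3).

*Step 2: part (b).* Choose the $v_i'$ in $O((L^2\delta)^4)$ ways. By (5.2), $\mu_j$ is then confined to an interval of length $O(L^{-2}\delta^{-j})$. Since $\delta^4\ge L^{-1}$, we may take
$$\ell_0=L^{-1},\qquad\ell_1=\dots=\ell_5=(L\delta)^{-1},\qquad\ell_6=(L\delta^2)^{-1},\qquad\ell_7=(L\delta^3)^{-1}.$$
By (5.3) the number of tuples is $\ll(L^2\delta)^8L^{-8}\delta^{-10}=\delta^{-2}L^8$.

*Step 3: part (a).* We recall a standard fact. Take finitely many points $p_a\in\mathbf R^5$ with weights $w_a\ge0$. Let $J(\eta)$ be the weighted number of pairs with $|p_{a,j}-p_{b,j}|\le\eta_j$ for all $j$. Let $\mathcal M(\eta)$ be the mean of $|\sum w_ae(t\cdot p_a)|^2$ over the box $|t_j|\le1/\eta_j$. Then for every fixed $C$,
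$$J(C\eta)\ll\mathcal M(\eta)\ll J(\eta).\tag{5.4}$$
Each inequality follows by majorizing the characteristic function of a box by a product of Fejér kernels.

Choose smooth weights $w_i\ge0$ adapted to $\Sigma_i$ and equal to 1 on the range of $v_i$. Put
$$G_i(t)=\sum_vw_i(v)\,e\Big(\sum_{j=0}^4t_j\Phi_j(v)\Big).$$
By (5.2) and (5.4), the number to be estimated is $\ll$ the mean of $|G_1G_2G_3G_4|^2$ over
$$|t_0|\le L^2,\qquad|t_1|,|t_2|\le L,\qquad|t_3|,|t_4|\le h^{-1}.\tag{5.5}$$
We use (5.3) with
$$\ell_0=L^{-1},\quad\ell_1=(L\delta)^{-1},\quad\ell_2=(L\delta^2)^{-1},\quad\ell_3=\min(1,h\delta^{-3}),\quad\ell_4=\min(1,h\delta^{-4}),$$
and $\ell_5=\ell_6=\ell_7=1$.

Let $C_0$ be a large constant. The part $|t_0|\le C_0L$ of (5.5) has relative measure $O(L^{-1})$. By (5.4) and (5.3) with $q=4$, its contribution is
$$\ll L^{-1}(L^2\delta)^8(L\delta)^{-3}\ell_3\ell_4\le\delta L^{12}h^{5/4},$$
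because $\ell_3\ell_4\le(h\delta^{-3})(h\delta^{-4})^{1/4}$.

On the rest of (5.5) the phase of $G_i$ is $t_0H(v)/L$, where
$$H(v)=|mz+n|\Big(1+\sum_{j=1}^4\frac{t_j}{t_0}\phi_j(\psi(v))\Big),\qquad|t_j/t_0|\le C_0^{-1}.$$
For large $C_0$, this is the support function of a smooth oval whose curvature is bounded above and below, with uniform bounds on all derivatives.

**Lemma 5.2** (2/3-estimate). *If $C_0L\le U\le|t_0|\le\min(2U,L^2)$, then in (5.5)*
$$|G_i(t)|\lesssim L^2U^{-1/2}\big(1+\delta(U/L)^{2/3}\big).$$

This is proved in the Appendix. Apply it to $G_3$ and $G_4$. By (5.4) and (5.3) with $q=2$, the mean of $|G_1G_2|^2$ over the box with $|t_0|\le2U$ is $\ll(L^2\delta)^4(L\delta)^{-3}\ell_3$. So the part $U\le|t_0|\le2U$ contributes
$$\lesssim(L^2\delta)^8(L\delta)^{-3}\ell_3\cdot\frac U{L^2}\big(U^{-2}\delta^{-4}+U^{2/3}L^{-8/3}\big).$$
Since $L\le U\le L^2$ and $\delta^{-4}\le L$, the factor after the dot is $O(L^{-4/3})$. The contribution is therefore
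$$\lesssim\delta^2L^{35/3}h\le\delta L^{12}h^{5/4}.$$
There are $O(\log L)$ dyadic values of $U$. Lemma 5.1 is proved.

## 6. Energy Levels of Almost Every Torus

*Proof of Theorem 1.2.* In (2.2) we have $L\le X^{3/7+\varepsilon}$, so $L^{1/6}\lesssim X^{1/14}$. By Theorem 4.1, each term of (2.2) has norm $\lesssim X^{1/2+1/14}=X^{4/7}$ in $L^6(\mathcal K)$. The flux enters only through unimodular constant factors in the $a_v$, so the bound is uniform in $\alpha$. Theorem 1.2 is proved.

*Proof of Theorem 1.1.* Let $\theta>4/7$, and let $\mathcal E_X$ be the set of $z\in\mathcal K$ such that $|\Lambda(R;z)|\ge X^\theta$ for some $R\in[X,2X]$. By (1.2),
$$\operatorname{Area}\mathcal E_X\lesssim X^{-6(\theta-4/7)}.\tag{6.1}$$
This is summable over $X=2^j$. By the Borel–Cantelli lemma, $\Lambda(R;z)=O(R^\theta)$ for almost every $z\in\mathcal K$. It remains to exhaust the half-plane by compact sets and to let $\theta$ decrease to $4/7$ along a sequence. Theorem 1.1 is proved.

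*Proof of Corollary.* Let $z\in\mathcal E_X$ and $|z'-z|\le d=cX^{\theta-2}$. Passing from $z$ to $z'$ multiplies the volume and every energy level by $1+O(d)$. The function $N(R)$ is monotone. So, if $c$ is small, there is $R'=R(1+O(d))$ with $|\Lambda(R';z')|\ge X^\theta/2$.

Hence the $d$-neighborhood of $\mathcal E_X$ also satisfies (6.1), and $\mathcal E_X$ can be covered by $\lesssim d^{-2}X^{-6(\theta-4/7)}$ discs of radius $2d$. The sum of the $s$-th powers of these radii over all $X=2^j$ converges when
$$s>2-\frac{6(\theta-4/7)}{2-\theta}.$$
Every exceptional $z\in\mathcal K$ lies in infinitely many of the sets $\mathcal E_{2^j}$. This proves the Corollary.

## Appendix. Proof of Lemma 5.2

By complex conjugation we may take $t_0>0$. Put $\lambda=t_0/L$, so that $1\le\lambda\le L$. Let $\Gamma$ be the oval $\{\lambda\nabla H(u):|u|=1\}$. Its normal at the point $\lambda\nabla H(u)$ is $u$, and its radius of curvature is comparable to $\lambda$.

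Note that $U^{-1/2}\le L^{-1/2}\le\delta^2$. As in [SSS], split $w_i$ smoothly into pieces supported in sectors of aperture comparable to $U^{-1/2}$, centered at unit vectors $u_\nu$. On such a sector use the coordinates
$$v=Ls_1u_\nu+LU^{-1/2}s_2u_\nu^\perp .$$
By homogeneity, all derivatives of $\lambda\big(H(v)-\nabla H(u_\nu)\cdot v\big)$ in $s_1,s_2$ are bounded. Hence the Fourier transform of the $\nu$-th piece of $w_i\,e(\lambda H)$ is $O(L^2U^{-1/2})$. It decays rapidly outside the rectangle centered at $\lambda\nabla H(u_\nu)$ with sides $L^{-1}$ along $u_\nu$ and $U^{1/2}L^{-1}$ along $u_\nu^\perp$.

Dilate these rectangles about their centers by $L^\varepsilon$. The centers are spaced $\gg U^{1/2}L^{-1}$ apart on $\Gamma$, so the dilated rectangles overlap $O(L^\varepsilon)$ times. They lie within distance $\eta=CL^{2\varepsilon-1}$ of an arc of $\Gamma$ of length $O(\lambda\delta)$. By Poisson summation,
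$$|G_i|\lesssim L^2U^{-1/2}(1+\mathcal N),$$
where $\mathcal N$ is the number of integer points within distance $\eta$ of this arc.

We bound $\mathcal N$ by Jarník's argument [Jar]. Cut the arc into $O(1+\delta\lambda^{2/3})$ pieces of length at most $c\lambda^{1/3}$. For small $c$ and large $L$, the $\eta$-neighborhood of a piece lies in a rectangle of area less than $1/2$. Its integer points are therefore collinear.

If three collinear points at mutual distances at least $s\ge1$ lie within $\eta$ of the piece, then the curvature bound gives $s^2\ll\lambda\eta\ll L^{2\varepsilon}$. So each piece carries $O(L^\varepsilon)$ integer points, and $\mathcal N\lesssim1+\delta\lambda^{2/3}$. Lemma 5.2 is proved.
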